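\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\CP}{{\mathbb C}{\mathbb P}}
\newcommand{\calX}{\mathcal X}
\newcommand{\calL}{\mathcal L}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Special Lagrangian fibrations in general type]{Special Lagrangian fibrations on degenerating manifolds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A holomorphic $n$-form on a polarized $n$-fold determines a K\"ahler metric which is Ricci flat away from the zeros of the form. We show that in a maximal degeneration, almost all the volume of this metric is fibered by special Lagrangian tori. This is the metric SYZ conjecture with the Calabi-Yau hypothesis removed. For tropical families of general type hypersurfaces, it holds uniformly for all holomorphic $n$-forms. The proof is analytic, and in the Calabi-Yau case it avoids valuatively independent bases and the minimal model program.
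\end{abstract}
\maketitle

\section{Introduction}

A polarized Calabi-Yau manifold carries a holomorphic volume form $\Omega$ and, by Yau \cite{Yau}, a Ricci flat K\"ahler metric. A Lagrangian submanifold on which $\Omega$ has constant phase is said to be {\em special}. Strominger, Yau and Zaslow \cite{SYZ} proposed to obtain the mirror manifold by dualizing a fibration by special Lagrangian tori. The {\em metric SYZ conjecture} asks for such a fibration on almost all the volume of a maximally degenerating family. After the work of Gross-Wilson \cite{GW} on K3 surfaces, and of Li \cite{LiF}, Hultgren-Jonsson-Mazzon-McCleerey \cite{HJMM} and others on hypersurfaces, it was proved by Li \cite{LiV} using the valuatively independent bases of Blum-Liu \cite{BL}. The construction of these bases rests on the birational geometry of Calabi-Yau pairs.

Much less is known for manifolds of general type. Mikhalkin \cite{Mi} fibered a hypersurface by tori over its tropical limit. Leung and Wan \cite{LW} proposed to extend the SYZ picture to such hypersurfaces. They found a basis of $H^{n,0}$ whose members concentrate on pieces resembling Calabi-Yau manifolds, and showed that Mikhalkin's Lagrangian fibers are special in an asymptotic sense. Fern\'andez de Bobadilla and Pe{\l}ka \cite{FP} constructed Lagrangian torus fibrations for auxiliary K\"ahler forms on more general degenerations. For the K\"ahler-Einstein metric Ruan \cite{Ruan} found minimal Lagrangian tori, but negative Ricci curvature makes them rigid, so they cannot form a fibration.

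The case of curves suggests which metric to use. A holomorphic $1$-form $\Omega$ defines a flat metric $|\Omega|^2$ with cone points at its zeros. When the curve acquires nodes at which $\Omega$ has nonzero residues, almost all the area lies in long cylinders. These are fibered by closed geodesics, that is, by special Lagrangians.

The same metric exists in higher dimensions. Let $(X,L)$ be a polarized $n$-fold and $0\ne\Omega\in H^0(X,\ell K_X)$, $\ell\ge1$. By \cite{Yau} there is a unique positive current $\omega_\Omega\in c_1(L)$ with bounded potentials such that
\begin{equation}\label{eq-yau}
\frac{\omega_\Omega^n}{(L^n)}=\frac{|\Omega|^{2/\ell}}{\int_X|\Omega|^{2/\ell}} .
\end{equation}
It is a smooth Ricci flat K\"ahler metric on $\{\Omega\ne0\}$, and all its Ricci curvature is concentrated, with negative sign, on the divisor of $\Omega$. Special Lagrangians in $\{\Omega\neq0\}$ are defined by the local $\ell$-th roots of $\Omega$.

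Let $\calX\to\D$ be a projective semistable degeneration over a disc, with a relatively ample line bundle $\calL$. Thus $\calX$ is smooth, the fibers $X_t$ are smooth connected $n$-folds for $t\neq0$, and $X_0$ is a reduced simple normal crossing divisor. Every algebraic one-parameter family of polarized manifolds takes this form after a base change and a rescaling of the polarization \cite{KKMS}. We write $\lambda=|\log|t||$. Any $\Omega\in H^0(\calX,\ell K_{\calX/\D})$ satisfies $\int_{X_t}|\Omega_t|^{2/\ell}=O(\lambda^n)$.

\begin{defn}
We call $\Omega$ {\em maximal} if $\lambda^{-n}\int_{X_t}|\Omega_t|^{2/\ell}$ has a positive limit as $t\to0$.
\end{defn}

A Calabi-Yau degeneration has a maximal form exactly when it is a maximal degeneration. We make no assumption on $K_{X_t}$ and prove the following.

\begin{mainthm}[Main Theorem]\label{thm-main}
Let $W\subset H^0(\calX,\ell K_{\calX/\D})$ be a finite dimensional subspace whose nonzero elements are all maximal. For every $\delta>0$ there is $t_\delta>0$ such that, for $0<|t|<t_\delta$ and $0\neq\Omega\in W$, there is an open set $U\subset X_t\setminus\{\Omega_t=0\}$ with the following properties:
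\begin{enumerate}
\item $U$ carries a fraction at least $1-\delta$ of the volume of $\omega_{\Omega_t}$;
\item $U$ is a smooth fiber bundle over an $n$-manifold, whose fibers are special Lagrangian tori for $(\omega_{\Omega_t},\Omega_t)$;
\item for the metric $\lambda\,\omega_{\Omega_t}$, the curvature of $U$ and the second fundamental forms of the fibers have norm less than $\delta$.
\end{enumerate}
\end{mainthm}

For the hypersurfaces of \cite{Mi,LW}, no choice of form is excluded. Let $\triangle_d\subset\R^{n+1}$ be the standard simplex of size $d\ge n+2$. Let $v:\triangle_d\cap\Z^{n+1}\to\Z$ induce a unimodular triangulation, fix $a_j\in\C^*$, and put
$$
V_t=\Big\{\sum_j a_jt^{v(j)}z^j=0\Big\}\subset\CP^{n+1}.
$$
Our parameter $t$ is the inverse of the one in \cite{LW}.

\begin{mainthm}\label{thm-hyp}
For every $\delta>0$ and all sufficiently small $t\neq0$, the conclusions of Theorem \ref{thm-main} hold on $(V_t,\mathcal O(1))$ for every nonzero holomorphic $n$-form on $V_t$.
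\end{mainthm}

For a member of the basis of \cite{LW}, the volume concentrates over one sphere of the tropical hypersurface, so each Calabi-Yau component gets a fibration by exactly special tori. For a generic form, the volume spreads over all these spheres (see \S\ref{sec-hyp}).

The last part of our proof follows Li \cite{LiF,LiNA}. Once the K\"ahler potential is uniformly close to a smooth convex model, Savin's theorem \cite{Savin} gives smooth convergence, and the tori are found by perturbation as in Zhang \cite{Zhang}. The difficulty is the uniform closeness. The potential is close to a convex function in $L^1$, but it may have deep thin wells along subvarieties. We exclude them near almost every point by a direct argument, which needs neither special bases nor a lower Ricci bound. Near a point where the convex limit is twice differentiable, wells have very small logarithmic slopes. As in Demailly's regularization \cite{De92}, $L^2$ sections of a suitable power of $\calL$ do not see such wells, and we use these sections as barriers.

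As in the Calabi-Yau case, the theorem concerns the generic region only. We do not construct singular fibers, and we do not prove that the limiting metric is independent of the sequence $t\to0$.

We set up the notation and state the key lemma in \S\ref{sec-pre}. The two theorems are deduced from it in \S\ref{sec-main}, and the lemma is proved in \S\ref{sec-lem}. The analytic results that we quote are listed as (A1)--(A6) in the appendix.

\section{Preliminaries}\label{sec-pre}

Throughout, we fix sequences $t_j\to0$ and $\Omega_j\to\Omega_\infty\ne0$ in $W$. We write $X=X_{t_j}$ and often omit the index $j$, which is always taken large. Constants $C$ do not depend on $j$. We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$.

\subsection{Corners and tubes}
A {\em corner} is a point $p\in X_0$ where $n+1$ components meet. Near $p$, choose coordinates with $t=z_0\cdots z_n$, and on $X$ write
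$$
z_\alpha=e^{-\lambda\zeta_\alpha},\qquad \zeta_\alpha=x_\alpha+\sqrt{-1}\,y_\alpha,\qquad \alpha=1,\dots,n,
$$
where $y_\alpha$ has period $2\pi/\lambda$. Let $\triangle=\{x_\alpha>0,\ \sum x_\alpha<1\}$. For $K\Subset\triangle$, the {\em tube} $T(K)=T_p(K)=\{x\in K\}$ is a subset of $X$ which shrinks to $p$ in $\calX$. The measure $d\nu=(\lambda/2\pi)^ndx\,dy$ on it projects to Lebesgue measure on $K$. A function on $\triangle$ which is constant outside a compact set is regarded as a function on $X$, equal to that constant off the tube. Smooth convergence on tubes always refers to the coordinates $\zeta$.

Near $p$ we have $\Omega=g\,(d\log z_1\wedge\dots\wedge d\log z_n)^{\otimes\ell}$ with $g$ holomorphic, and we put $\Res_p\Omega=g(p)$. Fix a smooth metric on $K_{\calX/\D}$, and let $\sigma$ be the volume form which it induces on $X$. In a chart where $m+1$ components meet, $\sigma$ has mass $O(\lambda^m)$. Hence the complement of $\bigcup_pT_p(K)$ has $\sigma$-mass at most $C\lambda^n|\triangle\setminus K|+O(\lambda^{n-1})$; compare \cite{BJ}.

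It follows that a form is maximal if and only if one of its residues is nonzero. Moreover, the probability measure $\mu$ on the right of \eqref{eq-yau}, formed with $\Omega_j$ on $X$, satisfies $\mu\le C\lambda^{-n}\sigma$, and on $T_p(K)$
\begin{equation}\label{eq-mu}
\frac{d\mu}{d\nu}\longrightarrow f_p:=\frac{n!\,|\Res_p\Omega_\infty|^{2/\ell}}{\sum_q|\Res_q\Omega_\infty|^{2/\ell}} .
\end{equation}
The convergence is uniform, and it is smooth if $f_p>0$. Note that $\sum_pf_p|\triangle|=1$.

\subsection{Uniform estimates}
After shrinking $\D$, fix a smooth metric on $\calL$ whose curvature $\beta$ is a K\"ahler form on $\calX$. Put $\theta=\lambda^{-1}\beta|_X$ and $V=\int_X\beta^n$. For a bounded $\theta$-plurisubharmonic ($\theta$-psh) function $\psi$, let
$$
\MA(\psi)=\lambda^nV^{-1}(\theta+dd^c\psi)^n,
$$
which is a probability measure. The solution of \eqref{eq-yau} is $\lambda(\theta+dd^c\varphi_j)$, where $\varphi_j$ is continuous and
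$$
\MA(\varphi_j)=\mu,\qquad \sup\varphi_j=0 .
$$
Near a corner, choose a frame $\mathbf e$ of $\calL$ with $|\mathbf e|^2=e^{-b}$, and put $\hat\psi=\psi+b/\lambda$. On tubes, $\hat\psi$ is psh and $b/\lambda\to0$ smoothly. Where $\psi$ is smooth,
\begin{equation}\label{eq-local}
\MA(\psi)=2^nn!\,V^{-1}\det(\hat\psi_{\alpha\bar\beta})\,d\nu .
\end{equation}

By (A3) and the Cauchy-Schwarz inequality, there is a constant $C_0$ such that, for bounded densities $g$,
\begin{equation}\label{eq-C0}
\MA(w)=g\mu,\quad \sup w=0,\quad \|g\|_{L^2(\mu)}\le2\quad\Longrightarrow\quad w\ge-C_0 .
\end{equation}
In particular $\varphi_j\ge -C_0$. The next lemma is a form of Ko{\l}odziej's stability estimate, proved by his method \cite{Ko03}.

\begin{lem}\label{lem-stab}
If $\psi_j$ are $\theta$-psh and $\mu\{\psi_j>\varphi_j\}\to0$, then $\psi_j\le\varphi_j+o(1)$ uniformly on $X$.
\end{lem}

\begin{proof}
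Replacing $\psi$ by $\max(\psi,\varphi)$, we may assume that $\psi$ is bounded. Let $E=\{\psi>\varphi\}$ and $m=\mu(E)$. The density of $\mu$ is positive almost everywhere, so an inequality between $\theta$-psh functions which holds $\mu$-almost everywhere holds everywhere. We may therefore assume $m>0$.

Solve $\MA(w)=(m^{-1/2}1_E+1-m^{1/2})\mu$ with $\sup w=0$. Then $w\ge-C_0$ by \eqref{eq-C0}. Put $s=2m^{1/2n}$ and $\psi'=(1-s)\psi+s(w-C_0)$. Since $w-C_0\le\varphi$, the set $E'=\{\psi'>\varphi\}$ lies in $E$, where $\MA(\psi')\ge s^n\MA(w)\ge2^n\mu$. The comparison principle gives $2^n\mu(E')\le\mu(E')$. Hence $\psi'\le\varphi$, and so $(1-s)(\psi-\varphi)\le2C_0s$.
\end{proof}

\subsection{Convex limits}
Fix a corner. We say that a uniformly bounded sequence of $\theta$-psh functions $\psi_j$ {\em has limit} $u$ if $u$ is convex on $\triangle$ and $\int_{T(K)}|\psi_j-u|\,d\nu\to0$ for all $K\Subset\triangle$.

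\begin{lem}\label{lem-limit}
Every uniformly bounded sequence of $\theta$-psh functions has a subsequence with a limit. If $\psi_j$ has limit $u$, then the convex functions $M_j(x)=\max_y\hat\psi_j(x+\sqrt{-1}\,y)$ converge to $u$ locally uniformly.
\end{lem}

\begin{proof}
Regard $\hat\psi_j$ as periodic psh functions of $\zeta$. A subsequence converges in $L^1_{\rm loc}(\triangle+\sqrt{-1}\,\R^n)$ to a bounded psh function $u$. The periods become dense, so $u$ is independent of $y$ and hence convex. Periodicity gives the convergence in $L^1(\nu)$.

The function $M_j$ is psh and independent of $y$, hence convex. Hartogs' lemma gives $M_j\le u+o(1)$ locally uniformly. Since $M_j\ge\hat\psi_j$, we get $M_j\to u$ in $L^1_{\rm loc}$. For convex functions this implies locally uniform convergence.
\end{proof}

\subsection{Key lemma}
Lemma \ref{lem-limit} bounds $\varphi_j$ pointwise from above only. The main point of this paper is the matching lower bound. We denote balls in $\R^n$ by $B(a,r)$.

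\begin{lem}\label{lem-key}
Let $p$ be a corner with $f_p>0$. After passing to a subsequence, $\varphi_j$ has a limit $u$ with the following property. At almost every $a\in\triangle$, the function $u$ has a second order Taylor polynomial $Q$, and
$$
\limsup_{j\to\infty}\ \sup_{T(B(a,r))}|\varphi_j-Q|=o(r^2)\qquad\mbox{as }r\to0 .
$$
\end{lem}

We postpone the proof to \S\ref{sec-lem}.

\section{Proof of the main theorem}\label{sec-main}

We first show that the metrics become semi-flat over an open set of full measure.

\begin{thm}\label{thm-conv}
After passing to a subsequence, the following holds at every corner $p$ with $f_p>0$. The sequence $\varphi_j$ has a limit $u$, and there is an open set $R_p\subset\triangle$ of full measure such that
\begin{enumerate}
\item $u$ is smooth on $R_p$ and $\det D^2u=2^nVf_p/n!$ there;
\item $\varphi_j\to u$ smoothly on $T_p(K)$ for every $K\Subset R_p$.
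\end{enumerate}
\end{thm}

\begin{proof}
Take a subsequence for which Lemma \ref{lem-key} holds at all these corners, and let $a$ and $Q$ be as in that lemma. Put $A=\frac14D^2Q\ge0$. On the unit ball of $\C^n$ consider
$$
h_j(\xi)=r^{-2}(\hat\varphi_j-Q)(a+r\xi).
$$
It is smooth, because $\Omega_j$ has no zeros near $p$. The matrix $A+(h_{j,\alpha\bar\beta})$ is positive. By \eqref{eq-mu} and \eqref{eq-local}, its determinant converges smoothly to $F=Vf_p/(2^nn!)>0$.

Given $\epsilon>0$, we have $|h_j|\le\epsilon$ if $r$ is small and then $j$ is large. The function $h_j-3\epsilon|\xi|^2$ has an interior maximum, which gives $F\le\det(A+3\epsilon I)$. As $\epsilon$ is arbitrary, $\det A\ge F$, and so $A>0$. Likewise an interior minimum of $h_j+3\epsilon|\xi|^2$ gives $\det(A-3\epsilon I)\le F$ for small $\epsilon$. Therefore $\det A=F$.

Now fix $r$ so small that Savin's theorem (A6) applies for large $j$. Together with Schauder estimates, it bounds all derivatives of $h_j$ on $\{|\xi|<1/4\}$ independently of $j$. By periodicity, all derivatives of $\varphi_j$ are bounded on $T(B(a,r/5))$. Hence $\varphi_j\to u$ smoothly there, and $\det D^2u=4^nF$. We let $R_p$ be the union of these balls.
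\end{proof}

\noindent{\em Remark:} The pair $(R_p,u)$ is an affine manifold with a solution of the real Monge-Amp\`ere equation. This is the input of the semi-flat SYZ transformation \cite{Leung}, which replaces $u$ by its Legendre transform and the tori by their duals.

\medskip
\noindent{\bf Proof of the main theorem.}
Suppose that it fails for some $\delta$ along $t_j\to0$ and $\Omega_j\in W\setminus\{0\}$. Scaling a form changes nothing, so we may assume $\Omega_j\to\Omega_\infty\ne0$. Pass to the subsequence of Theorem \ref{thm-conv}. Choose open sets $K_p\Subset K'_p\Subset R_p$ with $\sum f_p|K_p|>1-\delta$. By \eqref{eq-mu}, it suffices to fiber an open set containing $T_p(K_p)$, with property (3), for large $j$. We follow \cite[\S4]{Zhang}.

For $x$ in a compact neighborhood of $\overline{K'_p}$ in $R_p$, use the coordinates $w=\lambda(\zeta-x)$ on $\{|\re w|<1\}$, and put $\vartheta=\im w\in\R^n/2\pi\Z^n$. The form $\tilde\omega=\lambda^2dd^c\hat\varphi_j$ is the metric in (3), and it is exact on the tube. In the coordinates $w$ it converges smoothly, and uniformly in $x$, to the flat form
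$$
\frac1{4\pi}\sum u_{\alpha\beta}(x)\,d\re w_\alpha\wedge d\vartheta_\beta .
$$
Let $\tilde\Omega$ be the constant multiple of an $\ell$-th root of $\Omega_j$ whose period over the tori $\{\re w=\mbox{const}\}$ is $(2\pi)^n$. It converges smoothly to $(\sqrt{-1})^{-n}dw_1\wedge\dots\wedge dw_n$.

Consider the graphs $\re w=s(\vartheta)$, where $s$ is of class $C^{2,1/2}$ and has mean zero. The restrictions of $\tilde\omega$ and $\im\tilde\Omega$ to such a graph are an exact $2$-form and an $n$-form of integral zero. For the flat model both vanish at $s=0$, and their linearization is, up to constant factors,
$$
s\longmapsto\Big(d\sum u_{\alpha\beta}(x)s_\alpha\,d\vartheta_\beta,\ \ \operatorname{div}s\Big).
$$
This is the operator $(d,d^*)$ of the flat metric $D^2u(x)$, acting on $1$-forms orthogonal to the harmonic ones. It is an isomorphism onto the pairs just described, with inverse bounded uniformly in $x$.

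The implicit function theorem gives a unique small $s_x$ whose graph is special Lagrangian. It is smooth in $(x,\vartheta)$ and tends to zero in $C^{2,1/2}$. Its derivative with respect to $\lambda x$ also tends to zero, because the same is true of $\tilde\omega$ and $\tilde\Omega$. Hence, in the coordinates $\lambda\zeta$, the map
$$
\lambda x+\sqrt{-1}\,\vartheta\longmapsto\lambda x+s_x(\vartheta)+\sqrt{-1}\,\vartheta
$$
is uniformly $C^1$-close to the identity. For large $j$ it embeds $T_p(K_p')$ onto an open set containing $T_p(K_p)$. This gives the fibration, and (3) follows from the convergence to the flat model. We have reached a contradiction. \qed

\subsection{Other holomorphic forms on the fibers}
Let $\ell=1$ and let $\Omega'$ be any section of $K_{\calX/\D}$. On the tubes used above,
$$
\Omega'/\Omega_j\longrightarrow\Res_p\Omega'/\Res_p\Omega_\infty
$$
uniformly. So the fibers, which are exactly special for $\Omega_j$, are asymptotically special for all the other forms at once, with a phase depending on the form and on $p$.

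\subsection{Tropical hypersurfaces}\label{sec-hyp}
Write $m_j=a_jt^{v(j)}z^j$ and $f=\sum m_j$; in this subsection $i$ and $j$ are lattice points. Let $\Log_t(z)=\lambda^{-1}(\log|z_\alpha|)_\alpha$ and $l_j(x)=\langle j,x\rangle-v(j)$. The tropical hypersurface $\Pi_v$ is the corner locus of $\max l_j$. Its open $n$-faces $\mathfrak F(i,j)$ correspond to the edges of the triangulation.

If $i$ is an interior point of $\triangle_d$, the region $D_i$ where $l_i$ is largest is a bounded polytope, and $\partial D_i\subset\Pi_v$ is a sphere. The forms
$$
\Omega_{i,t}=\Res\Big(\frac{m_i}{f}\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_{n+1}}{z_{n+1}}\Big),
$$
for interior $i$, are a basis of $H^{n,0}(V_t)$. Up to scale, it is the basis of \cite{LW}.

\begin{lem}\label{lem-trop}
Let $\Omega_t=\sum c_i\Omega_{i,t}$, and put $c_j=0$ for $j\in\partial\triangle_d$. Up to a dimensional constant, $\lambda^{-n}(\Log_t)_*|\Omega_t|^2$ converges weakly, together with its total mass, to
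$$
\sum_{\{i,j\}}|c_i-c_j|^2\,\operatorname{vol}_{\mathfrak F(i,j)},
$$
where $\operatorname{vol}$ is the lattice normalized Lebesgue measure.
\end{lem}

\begin{proof}
There is $\epsilon>0$ such that, at every $x$, the indices $j$ with $l_j(x)>\max_k l_k(x)-\epsilon$ belong to one simplex of the triangulation. Indeed, for any set $S$ not contained in a simplex, $\max_k l_k-\min_{j\in S}l_j$ is a positive piecewise affine function, so it has a positive minimum. The vertices of a simplex are affinely independent. Hence for small $t$
$$
\max_\alpha|z_\alpha\partial_\alpha f|\ge c\max_j|m_j|\qquad\mbox{on }V_t\cap(\C^*)^{n+1}.
$$
With respect to the invariant metric of $(\C^*)^{n+1}$, the norm of $\Omega_{i,t}$ is therefore at most
$$
C|m_i|/\max_j|m_j|\le Ce^{-c\lambda\operatorname{dist}(\Log_tz,\,D_i)}.
$$

The part of $V_t$ over a ball of radius $1/\lambda$ has bounded invariant volume, since the coordinate projections have degree at most $d$. It is empty unless the ball is within $C/\lambda$ of $\Pi_v$. So the mass is $O(\lambda^n)$. All but an arbitrarily small multiple of $\lambda^n$ lies over small neighborhoods of compact subsets of the open bounded $n$-faces.

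Near such a subset of $\mathfrak F(i,j)$, choose monomial coordinates $z'_1,\dots,z'_n,z^{j-i}$, which is possible because $j-i$ is primitive. Then $V_t$ is a graph over $z'$, we have $m_i/m_j\to-1$, and the other monomials are negligible. Thus
$$
\Omega_t=\pm(c_i-c_j+o(1))\,d\log z'_1\wedge\dots\wedge d\log z'_n,
$$
and the lemma follows by integration.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm-hyp}.}
After a base change, choose a semistable model $\calX$ on which a power of $\mathcal O(1)$ extends to a relatively ample bundle. Let $s$ be the new parameter. By Lemma \ref{lem-trop}, each $ds\wedge\Omega_{i,t}$ is square integrable near $X_0$, so $\Omega_{i,t}$ extends to a section of $K_{\calX/\D}$. Let $W$ be the span of these sections.

If $(c_i)\neq0$, then $c_i\neq c_j$ on some edge, because the edge graph is connected and $c$ vanishes on $\partial\triangle_d$. So every nonzero element of $W$ is maximal. Since $W$ restricts onto $H^{n,0}(V_t)$, the main theorem applies to all holomorphic $n$-forms. \qed

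\section{Proof of the key lemma}\label{sec-lem}

We fix the corner $p$ and assume, by Lemma \ref{lem-limit}, that $\varphi_j$ has a limit $u$. The form $\theta$ is exponentially small on tubes, so we begin by choosing a better reference form.

\begin{lem}\label{lem-rho}
There are uniformly bounded smooth functions $\rho$ on $X$, equal on each tube at $p$ to a fixed polynomial $\rho(x)$, such that $\omega'=\theta+dd^c\rho$ is K\"ahler and $\omega'\ge\epsilon_0\,dd^c|x|^2$ on these tubes, with $\epsilon_0>0$ fixed. In particular $\pm dd^c\chi\le C_\chi\omega'$ for every smooth function $\chi(x)$ which is constant outside a compact subset of $\triangle$.
\end{lem}

\begin{proof}
For each component $E$ of $X_0$, let $1_E$ be the canonical section of $\mathcal O(E)$. Choose a smooth metric such that, near $p$, $|1_E|=|z_\alpha|$ if $E=\{z_\alpha=0\}$, and $|1_E|=1$ if $p\notin E$. The functions $x_E=-\lambda^{-1}\log|1_E|$ are uniformly bounded on $X$ and satisfy $\pm dd^cx_E\le C\theta$. For small $\epsilon_0$, the function $\rho=\epsilon_0\sum x_E^2$ has
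$$
\theta+dd^c\rho\ge\tfrac12\theta+2\epsilon_0\sum dx_E\wedge d^cx_E ,
$$
which gives the assertions.
\end{proof}

Next we show that $\varphi_j$ can be touched from below, with a quadratic gap, over almost every point. For $a\in\triangle$, fix $R\in(0,1]$ with $B(a,2R)\Subset\triangle$. We regard
$$
d_a=\min(|x-a|,R)
$$
as a function on $X$.

\begin{lem}\label{lem-peak}
After passing to a subsequence, the following holds for almost every $a\in\triangle$. There are $c>0$ and uniformly bounded $\theta$-psh functions $\psi_j$, having a limit $u'$, such that
$$
\psi_j\le\varphi_j-c\,d_a^2\quad\mbox{on }X,\qquad u'(a)=u(a).
$$
\end{lem}

\begin{proof}
Fix a ball $B\Subset\triangle$ and points $a_0,\dots,a_n\in\R^n$ whose convex hull contains $B$. Let $D\geq 1+|x-a_k|^2$ for all $x\in\triangle$ and all $k$. Choose $\chi\in C_c^\infty(\triangle)$ with $0\le\chi\le1$ and $\chi=1$ on $B$, and put
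$$
q_k=\chi\,|x-a_k|^2+(1-\chi)D .
$$
For $c\in\{1,\frac12,\frac13,\dots\}$, let $P=P_{k,j}$ be the largest $\theta$-psh function below $\varphi_j-cq_k$. Then
$$
0\le\varphi_j-P\le cD .
$$
By a diagonal argument, all these sequences have limits, for a countable family of balls $B$ covering $\triangle$. The limit $u_k$ of $P_{k,j}$ satisfies $u_k\le u-cq_k$.

By (A2), $\MA(P)$ is carried by the contact set $S=\{P+cq_k=\varphi_j\}$. On $T(B)$ the function $q_k$ is psh, so (A2) also gives
$$
\MA(P)\le1_S\,\MA(P+cq_k)\le1_S\,\mu\qquad\mbox{on }T(B).
$$
Let $\chi_0\in C_c^\infty(B)$ be nonnegative. Integrating by parts, and using $dd^c\chi_0\le C\omega'$, we obtain
\begin{align*}
\int_{X\setminus S}\chi_0\,d\mu&\le\int_X\chi_0\,\big(\MA(\varphi_j)-\MA(P)\big)\\
&=\frac{\lambda^n}V\sum_{i=0}^{n-1}\int_X(\varphi_j-P)\,dd^c\chi_0\wedge(\theta+dd^c\varphi_j)^i\wedge(\theta+dd^cP)^{n-1-i}\\
&\le nCD\,c .
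\end{align*}
On $S\cap T(B)$ we have $u-cq_k-u_k\le|\varphi_j-u|+|P-u_k|$, which tends to zero in $L^1(\nu)$. With \eqref{eq-mu} this gives
$$
f_p\int_{\{u_k<u-cq_k\}}\chi_0\,dx\le nCD\,c .
$$
Here $C$ depends on $\chi_0$ but not on $c$. Hence for almost every $a\in B$ there is $c$ such that $u_k(a)=u(a)-cq_k(a)$ for all $k$.

Write $a=\sum s_ka_k$ as a convex combination and put $e=\sum s_k|a-a_k|^2\le D-1$. Then $\sum s_k|x-a_k|^2=|x-a|^2+e$, so
$$
\sum s_kq_k-e\ \ge\ \chi|x-a|^2+(1-\chi)\ \ge\ d_a^2 ,
$$
and the left side vanishes at $a$. The functions $\psi_j=\sum s_kP_{k,j}+ce$ are as required.
\end{proof}

\noindent{\bf Proof of the key lemma \ref{lem-key}.}
By Alexandrov's theorem, $u$ has a second order Taylor polynomial $Q$ at almost every point. Let $a$ be such a point at which Lemma \ref{lem-peak} also holds. Let $0<\eta<1$, and let $r<R/4$ be sufficiently small in terms of $\eta$. Below, constants may depend on $a$, but not on $\eta$, $r$ or $j$. Limits in $j$ are taken with $\eta$ and $r$ fixed.

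Lemma \ref{lem-limit} gives the required upper bound for $\varphi_j$. For the lower bound, take any subsequence and any points $\mathsf p_j\in T(B(a,r))$ such that $x_j=x(\mathsf p_j)$ converges to some $x_*$. Since $u-Q=o(r^2)$ on $B(a,r)$ and $\eta$ is arbitrary, it suffices to prove
\begin{equation}\label{eq-goal}
\liminf_j\varphi_j(\mathsf p_j)\ge u(x_*)-C\eta r^2 .
\end{equation}
We shall use the weight
$$
\Phi_j=(1-\eta)\varphi_j+\eta\psi_j\ \le\ \varphi_j-c\eta\,d_a^2 ,
$$
which has limit $u_\eta=(1-\eta)u+\eta u'$. Put $M_j(x)=\max_y\hat\Phi_j$ and $\gamma=\nabla Q(x_*)$. In the coordinates $w=\lambda(\zeta-\zeta(\mathsf p_j))$, define the psh function
$$
G_j(w)=\lambda\big(\hat\Phi_j-M_j(x_j)\big)-\gamma\cdot\re w .
$$

\medskip
\noindent{\bf Step 1:} There is an integer $k$, independent of $j$, such that for large $j$
\begin{equation}\label{eq-k}
C^{-1}\le k\eta r\le C,\qquad\int_{|w|<1}e^{-kG_j}\le C .
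\end{equation}

\noindent{\em Proof of Step 1:}
For small $r$ we have $|u-Q|\le\eta^2r^2$ on $B(a,3r)$. Testing with increments of length $\eta r$, we see that every subgradient of $u$ at $x_*$ is within $C\eta r$ of $\gamma$.

Let $l$ be the tangent affine function of $u$ at $a$. Since $u'\le u$ and $u'(a)=u(a)$, any supporting function of $u'$ at $a$ equals $l$. Hence $0\le u'-l\le u-l\le Cr^2$ on $B(a,3r)$. So every subgradient of $u'$ at $x_*$ is within $Cr$ of $\nabla u(a)$, and therefore within $Cr$ of $\gamma$. It follows that the subgradients of $u_\eta$ at $x_*$ are within $C\eta r$ of $\gamma$, and that
\begin{equation}\label{eq-ueta}
u_\eta(x_*)\ge u(x_*)-C\eta r^2 .
\end{equation}

The convex functions $M_j$ converge to $u_\eta$ locally uniformly. So their subgradients at points tending to $x_*$ accumulate only at subgradients of $u_\eta$ at $x_*$. On the ball $|w|<2\pi\sqrt n$, this gives for large $j$
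$$
G_j(w)\le\lambda\big(M_j(x_j+\lambda^{-1}\re w)-M_j(x_j)\big)-\gamma\cdot\re w\le C_1\eta r .
$$
By the definition of $M_j$, the function $G_j$ vanishes at some point of $\sqrt{-1}\,[-\pi,\pi]^n$. We apply (A4) to $G_j/(C_1\eta r)$ and take $k=\lfloor\alpha_n/(C_1\eta r)\rfloor$.

\medskip
\noindent{\bf Step 2:} There are functions $\Gamma_j$ on $X$ such that for large $j$
$$
dd^c\Gamma_j\ge-C_2\omega',\qquad\Gamma_j\le C(d_a+r),
$$
and $\lambda\Gamma_j=\log|w|^2+O(1)$ on $\{|w|<1\}$.

\noindent{\em Proof of Step 2:}
The function
$$
\Gamma^0_j=\lambda^{-1}\log\sum_{\alpha=1}^n\big(|e^{w_\alpha}-1|^2+|e^{-w_\alpha}-1|^2\big)
$$
is well defined and psh on the tube. It is at most $2|x-x_j|+C/\lambda$, and it is positive where $|x-x_j|\ge R/8$. Fix a smooth function $H(x)$ equal to $-1$ near $\overline{B(a,R/2)}$ and to $10$ outside $B(a,R)$. Let $\Gamma_j$ be $\Gamma_j^0$ on $T(B(a,R/2))$, let it be $\max(\Gamma_j^0,H)$ on the rest of $T(B(a,2R))$, and let it be $10$ elsewhere. The definitions agree near the two interfaces. Lemma \ref{lem-rho} gives the lower bound for $dd^c\Gamma_j$, and the other two properties follow from the formula for $\Gamma_j^0$.

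\medskip
\noindent{\bf Step 3:} There are integers $m\le m'$, independent of $\eta$, $r$ and $j$, and $\theta$-psh functions $\Psi_j$ such that, with $N=k+m'$,
\begin{equation}\label{eq-value}
N\Psi_j(\mathsf p_j)\longrightarrow k\,u_\eta(x_*)+m\rho(x_*),
\end{equation}
and, outside a set whose $\mu$-measure tends to zero,
\begin{equation}\label{eq-upper}
N\Psi_j\le k\Phi_j+m\rho+C(d_a+r).
\end{equation}

\noindent{\em Proof of Step 3:}
Fix $m\ge nC_2+1$. Multiply the smooth metric of $\calL^{k+m}|_X$ by $e^{-\lambda(k\Phi_j+m\rho+n\Gamma_j)}$. The curvature of the resulting singular metric is
$$
\lambda\big(k(\theta+dd^c\Phi_j)+m\omega'+n\,dd^c\Gamma_j\big)\ge\lambda\omega' .
$$
Put $A_j=kM_j(x_j)+m\rho(x_j)$. On the ball $\{|w|<1\}$, which embeds in $X$, consider the holomorphic section
$$
s_0=e^{(\lambda A_j+k\gamma\cdot w)/2}\,dw_1\wedge\dots\wedge dw_n\otimes\mathbf e^{k+m}
$$
of $K_X\otimes\calL^{k+m}$. We write $|\cdot|$ for the norm given by the fixed smooth metrics on $K_{\calX/\D}$ and $\calL$. On this ball $\lambda(\hat\rho-\rho(x_j))$ is bounded. So the measure $|s_0|^2e^{-\lambda(k\Phi_j+m\rho)}\sigma$ is comparable to $e^{-kG_j}$ times Lebesgue measure in $w$, and has bounded mass by Step 1.

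Let $\chi(w)$ be a cutoff function on the ball, equal to $1$ for $|w|\le1/2$. By Lemma \ref{lem-rho} we have $\lambda\omega'\ge\epsilon_0\lambda^{-1}dd^c|\re w|^2$, so $|\bar\partial\chi|^2_{\lambda\omega'}\le C\lambda$. Also $\lambda\Gamma_j$ is bounded on the support of $\bar\partial\chi$. By (A5) we can solve $\bar\partial s_1=\bar\partial(\chi s_0)$ with
$$
\int_X|s_1|^2e^{-\lambda(k\Phi_j+m\rho+n\Gamma_j)}\,\sigma\le C\lambda .
$$
The section $s_1$ is holomorphic near $\mathsf p_j$. It vanishes at $\mathsf p_j$, because $|w|^{-2n}$ is not integrable. Thus $s=\chi s_0-s_1$ is holomorphic and $s(\mathsf p_j)=s_0(\mathsf p_j)$. By Step 2 and the bound $\mu\le C\sigma$,
\begin{equation}\label{eq-L2}
\int_X|s|^2e^{-\lambda(k\Phi_j+m\rho+C(d_a+r))}\,d\mu\le C\lambda .
\end{equation}

Choose $m'\geq m$ so that the curvature of $K_{\calX/\D}$ is at most $(m'-m)\beta$. Then $\Psi_j=(N\lambda)^{-1}\log|s|^2$ is $\theta$-psh. We have $N\Psi_j(\mathsf p_j)=A_j+O(N/\lambda)$, which gives \eqref{eq-value}. By \eqref{eq-L2} and Chebyshev's inequality, \eqref{eq-upper} holds, with a larger constant, outside a set of measure at most $C\lambda e^{-\lambda r}$.

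\medskip
\noindent{\bf Completion of the proof:}
Put $\kappa=m\rho(a)-m'u(a)$. Outside a set whose $\mu$-measure tends to zero,
$$
m\rho-m'\varphi_j\le\kappa+C(d_a+r).
$$
On $T(B(a,R))$, this holds because $\varphi_j\to u$ in measure and $u$ and $\rho$ are Lipschitz there. Elsewhere it holds because $d_a=R$ and the left side is bounded.

We add this inequality to \eqref{eq-upper} and use the quadratic gap of $\Phi_j$. Outside a set whose measure tends to zero, we get
$$
N(\Psi_j-\varphi_j)\le\kappa-ck\eta\,d_a^2+C(d_a+r)\le\kappa+\frac{C}{k\eta}+Cr\le\kappa+Cr ,
$$
where the last step uses \eqref{eq-k}. By Lemma \ref{lem-stab}, the inequality $N(\Psi_j-\varphi_j)\le\kappa+Cr+o(1)$ holds everywhere on $X$. Evaluating it at $\mathsf p_j$, and using \eqref{eq-value}, \eqref{eq-ueta} and \eqref{eq-k}, we find
\begin{align*}
N\liminf_j\varphi_j(\mathsf p_j)&\ge k\,u_\eta(x_*)+m\rho(x_*)-\kappa-Cr\\
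&\ge k\,u(x_*)-Ck\eta r^2+m'u(a)-Cr\\
&\ge N\,u(x_*)-Cr .
\end{align*}
Since $1/N\le C\eta r$, this is \eqref{eq-goal}. The key lemma is proved. \qed

\section{Appendix: Quoted analytic results}

In (A1) and (A2), $(X,\theta)$ is a compact K\"ahler manifold and $\MA$ is normalized to have mass one.

\medskip\noindent{\bf (A1)} For every probability measure $\mu'$ with bounded density, there is a unique continuous $\theta$-psh function $w$ with $\MA(w)=\mu'$ and $\sup w=0$ \cite{Ko98,GZ}. If the density is a positive smooth function times a positive power of the norm of a holomorphic section, then $w$ is smooth away from the zeros of the section \cite{Yau}.

\medskip\noindent{\bf (A2)} For bounded $\theta$-psh functions, $\int_{\{\psi>\varphi\}}\MA(\psi)\le\int_{\{\psi>\varphi\}}\MA(\varphi)$. If $\psi\le\varphi$ are bounded and $\theta$-psh on an open set, then $1_{\{\psi=\varphi\}}\MA(\psi)\le\MA(\varphi)$ there. If $P$ is the largest $\theta$-psh function below a continuous function $F$, then $\MA(P)$ is carried by $\{P=F\}$. These are results of Bedford-Taylor theory; see \cite{GZ}.

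\medskip\noindent{\bf (A3)} In the setting of \S\ref{sec-pre}, there are $\alpha,A>0$, independent of $t$, such that $\lambda^{-n}\int_{X_t}e^{-\alpha\psi}\sigma\le A$ for all $\theta$-psh $\psi$ with $\sup\psi=0$. This is \cite[Theorem 2.9]{LiS} with all $a_i=0$; it does not assume that the fibers are Calabi-Yau. If a probability measure $\mu'$ satisfies $\int e^{-\alpha\psi}d\mu'\le A$ for all such $\psi$, then the solution in (A1) satisfies $w\ge-C(n,\alpha,A)$ \cite[Theorem 3.1]{LiS}.

\medskip\noindent{\bf (A4)} There are $\alpha_n,C_n>0$ with the following property. If $G\le1$ is psh on $\{|w|<2\pi\sqrt n\}\subset\C^n$ and $G\geq0$ at some point with $|w|\le\pi\sqrt n$, then $\int_{|w|<1}e^{-\alpha G}\le C_n$ for $0\le\alpha\le\alpha_n$. This is Skoda's theorem for a compact family of psh functions \cite{Ze}.

\medskip\noindent{\bf (A5)} Let $L$ be a line bundle on a projective manifold, with a singular metric whose curvature dominates a K\"ahler form $\omega$. Every $\bar\partial$-closed square integrable $L$-valued $(n,1)$-form $g$ equals $\bar\partial s$ for some $s$ with $\|s\|^2\le C_n\|g\|^2$. The $L^2$ norms are taken with respect to that metric and $\omega$ \cite{De82}.

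\medskip\noindent{\bf (A6)} For every positive Hermitian matrix $A$ there are $\epsilon,C>0$ with the following property. Let $h$ be smooth on the unit ball of $\C^n$, with $A+(h_{\alpha\bar\beta})>0$, $|h|\le\epsilon$ and $\|\det(A+(h_{\alpha\bar\beta}))-\det A\|_{C^2}\le\epsilon$. Then $\|h\|_{C^3}\le C$ on the ball of radius $1/2$. This is Savin's theorem \cite{Savin}, in the form stated in \cite[\S2.4]{LiNA}.

\end{document}
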